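\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{The Growth Series of Non-Soluble Baumslag-Solitar Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the growth series of $BS(p,q)$, $1<p<q$, in the standard generators, when $p$ divides $q$. We prove that it is irrational for all but finitely many such pairs, including every $BS(2,2k)$ with $k\geq 2$. When $q$ is odd we show that the series is algebraic; thus $BS(3,9)$ has a growth series that is algebraic but not rational. For all the groups covered by the irrationality theorem we also prove that the conjugacy growth series is transcendental and that the conjugacy and standard growth rates agree.
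\end{abstract}

\maketitle

\section{Introduction}

The \emph{growth series} of a group with a finite generating set is the power series whose $n$th coefficient counts the elements of word length $n$. For the Baumslag-Solitar groups
\[BS(p,q)=\gen{a,t\mid ta^pt^{-1}=a^q}\]
with generators $\{a,t\}$, this series is rational when $p=q$, by Edjvet and Johnson \cite{EJ}, and when $p=1$, by Brazil \cite{Brazil} and Collins, Edjvet and Gill \cite{CEG}. Ciobanu, Evetts and Ho \cite{CEH} used the geodesics of \cite{CEG} to prove that $BS(1,k)$, $k\geq2$, has a transcendental conjugacy growth series and equal conjugacy and standard growth rates. They conjectured that both statements hold far more widely.

For $1<p<q$ even the standard growth series has remained unknown. Computing it is a problem of Grigorchuk and de la Harpe \cite{GH}, and it has not been decided for any such pair whether the series is rational (see \cite{FKS,SS}). The closest earlier work concerns the case $p\mid q$. There Freden, Knudson and Schofield \cite{FKS} showed that the subgroup $\gen a$ has rational relative growth, Diekert and Laun \cite{DL} computed geodesics in polynomial time, and Adams and Freden \cite{AF} studied the growth of the Bass-Serre tree.

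In this paper we decide rationality for all but finitely many pairs with $p\mid q$. Let $q=kp$ with $p,k\geq 2$. Our main result is that \emph{the growth series of $BS(p,q)$ with respect to $\{a,t\}$ is not rational} whenever one of the following holds:
\begin{itemize}
\item[(A)] $p=2$;
\item[(B)] $q$ is odd and $q\geq p^2$;
\item[(C)] $p\geq 3$ and $q-p\geq 64$.
\end{itemize}
The smallest example is $BS(2,4)$. As far as we know, these are the first one-relator presentations shown to have irrational growth. We also prove that the series is algebraic whenever $q$ is odd, and that under (A), (B) or (C) both conclusions of \cite{CEH} hold for $BS(p,q)$. The method does not apply when $p\nmid q$.

The proof does not require a closed formula. We express the growth series through the solution of a non-linear equation in a Banach algebra. The solutions form a curve, which turns back at a point $z_0$ lying strictly beyond the radius of convergence $\rho$ of the growth series. We follow the curve around this turn and back to $z=\rho$, and show that on the second visit our expression has no pole. A rational function would have a pole on both visits.

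Section \ref{sec:prelim} describes geodesics and sets up the algebra in which we count. Section \ref{sec:formula} gives the equations for the growth series and proves algebraicity for odd $q$ (Theorem \ref{thm:algebraic}). Section \ref{sec:operators} contains the estimates, which treat (A), (B) and (C) separately. The main result is Theorem \ref{thm:main} in Section \ref{sec:main}. Conjugacy growth is the subject of Section \ref{sec:conj} (Theorem \ref{thm:conj}), and Section \ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Growth series}
Throughout, $q=kp$ with $p,k\geq2$, $G=BS(p,q)$, and $|g|$ is word length with respect to $\{a,t\}$. The growth series and the conjugacy growth series are
\[S(z)=\sum_{g\in G}z^{|g|},\qquad \Gamma(z)=\sum_{\gamma}z^{\min\{|g|\,:\,g\in\gamma\}},\]
where $\gamma$ runs over the conjugacy classes. The two growth rates are the reciprocals of their radii of convergence. Let $\rho$ be the radius of convergence of $S$. Geodesics are freely reduced words that avoid the relator, so $\rho>\frac13$.

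We will use the analytic implicit function theorem in Banach spaces. We will also use Pringsheim's theorem: a power series with non-negative coefficients and finite radius of convergence $R$ is singular at $R$ \cite[Theorem IV.6]{FS}.

\subsection{Baumslag-Solitar groups}
Put $b=a^p$, so that $b^kt=tb$. A word $a^{x_0}t^{\epsilon_1}a^{x_1}\cdots t^{\epsilon_n}a^{x_n}$, with $\epsilon_i=\pm1$, is \emph{reduced} if it contains no $ta^xt^{-1}$ with $p\mid x$ and no $t^{-1}a^xt$ with $q\mid x$. Equivalently, it traces a geodesic in the Bass-Serre tree. By Britton's lemma \cite[\S IV.2]{LS}, two reduced words represent the same element exactly when they differ by sliding powers of $b$ across the letters $t^{\pm1}$ using $b^{kc}t=tb^c$. The \emph{height} of the syllable $a^{x_i}$ is $\epsilon_1+\dots+\epsilon_i$. We write $\ell(g)$ for the least length of a reduced word for $g$, and put $\lambda(n)=|b^n|$.

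Let $V=\gen{t^{-i}at^i: i\geq0}$. It consists of the elements whose reduced words end at height $0$ and never rise above it; such words are called valleys in \cite{DL}. The element $b$ is a power of each generator of $V$, so it is central in $V$. The next lemma is close to the analysis of geodesics in \cite{DL,FKS}.

\begin{lemma}\label{lem:geo}
\begin{enumerate}
\item $\lambda(n)=\min\{p|n|,\ 2+\min_c(\lambda(c)+p|n-kc|)\}$.
\item Cut a reduced word for $g$, within a syllable of maximal height, into words for $g_1$ and $g_2$. Then $|g|=\min_y\big(\ell(g_1b^{-y}g_2)+\lambda(y)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts the inequality $\leq$ is clear. Call a word $tut^{-1}$ with $u\in\gen b$ an \emph{upward pinch}, and a word $t^{-1}ut$ with $u\in\gen{b^k}$ a \emph{downward pinch}; here $u$ is any word for such an element. An upward pinch $x$ commutes with $V$. Hence
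\begin{itemize}
\item[$(*)$] no geodesic contains $xvt$ or $t^{-1}vx$ with $v\in V$,
\end{itemize}
since exchanging $x$ and $v$ produces a free cancellation.

Suppose a geodesic contains a downward pinch, and let $t^{-1}ut$ be a shortest one. Then $u$ is a product of letters $a^{\pm1}$ and upward pinches, and $(*)$ excludes the latter. So $u$ is the word $a^{qc}$ for some $c$, and $a^{pc}$ is shorter than $t^{-1}ut$, a contradiction.

A geodesic is therefore a reduced word with upward pinches inserted in its syllables. For $b^n$ there is at most one pinch, by $(*)$, and (1) follows. In general, $(*)$ forces all the pinches to lie at maximal height. The subwords between syllables of that height represent elements of $V$, so the pinches can be moved to the cut. Together they represent some $b^y$ and have length at least $\lambda(y)$. Deleting them leaves a reduced word for $g_1b^{-y}g_2$.
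\end{proof}

It follows that $\lambda(n)=O(\log|n|)$. Also $\Lambda(z)=\sum_nz^{\lambda(n)}$ is at most $\sum_{i\geq0}z^{2i}\big(\frac{1+z^2}{1-z^2}\big)^{i+1}$, and so it converges at $z=\frac58$.

\subsection{Profiles}
A \emph{profile} is a convex function $f\colon\Z\to\Z_{\geq0}$ whose slopes $f(n+1)-f(n)$ equal $-p$ for $n\ll0$ and $p$ for $n\gg0$. Its \emph{shape} is its class modulo translations and additive constants. A shape is determined by its finite multiset of slopes in $(-p,p)$. The infimal convolution
\[(f*g)(n)=\min_c\big(f(c)+g(n-c)\big)\]
merges these multisets. So the shapes form a free commutative monoid $\PP$ on generators $u_s$, $|s|<p$. Its identity is $e(n)=p|n|$, which we also write as $1$. We represent each shape by a profile vanishing at $0$. For any profile $f$ we let $[f]$ be $z^{\min f}$ times its shape.

We work with formal sums $X=\sum_{f\in\PP}X_ff$, and write $X\geq0$ if all $X_f\geq0$. The \emph{mass} $m(X)=\sum X_f$ is multiplicative. Define linear maps $\Phi$ and $\tau$, depending on $z$, by
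\[\Phi f=\sum_{i=0}^{k-1}\big[(c\mapsto f(i+kc))*e\big],\qquad \tau(f)=\sum_{n\in\Z}z^{(f*\lambda)(n)}.\]
We call $i\in\Z/k\Z$ the \emph{offset}. The shape at offset $i$ is obtained by adding up the slopes of $f$ in consecutive blocks of $k$ and truncating the sums to $[-p,p]$.

Put $L_HX=\Phi(HX)$. We view $L_H^je$ as a sum over \emph{paths} of $j$ steps in $\PP$ starting at $e$. A step from $f$ consists of a shape $g$ and an offset, and contributes $H_g$ times the corresponding term of $\Phi(fg)$. For $\bg=(g_1,\dots,g_j)$ let
\[\kappa_\bg(N)=\min\Big\{\sum_{i=1}^jg_i(n_i)+p|n_{j+1}|\ :\ \sum_{i=1}^{j+1}n_ik^{i-1}=N\Big\}.\]
We call the $n_i$ \emph{digits}. By induction on $j$, the sequences of offsets correspond to the residues $N$ modulo $k^j$, and
\begin{equation}\label{eq:paths}
L_H^je=\sum_{\bg}H_{g_1}\cdots H_{g_j}\sum_{N\bmod k^j}\big[c\mapsto\kappa_\bg(N+k^jc)\big].
\end{equation}

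\section{Growth series formulas}\label{sec:formula}

In this section we count the cosets of $\gen b$, first in $V$ and then in $G$, recording for each coset $g\gen b$ the function $n\mapsto\ell(gb^n)$.

\subsection{The equations}
Let $D=1+\sum_{r=1}^{p-1}z^{\min(r,p-r)}u_{2r-p}$. Given $C$, define
\begin{equation}\label{eq:defs}
J=\frac1{1-(D-1)C},\qquad E=zDJ,\qquad F=D(1+C)J.
\end{equation}

\begin{proposition}\label{prop:formula}
Let $C$ be the unique power series in $z$, with coefficients in $\Z[\PP]$, satisfying
\begin{equation}\label{eq:C}
C=\N(z,C):=z^2(\Phi F-1).
\end{equation}
Then
\begin{equation}\label{eq:S}
S=\tau\big(F+2DJM+(D-1)JM^2\big),\quad\text{where}\quad M=(1-L_E)^{-1}z\Phi F.
\end{equation}
\end{proposition}

\begin{proof}
Call $v\in V$ \emph{admissible} if its reduced words remain reduced when preceded by $t$. Let $\A$ be the set of elements $v_1tv_2t\cdots v_jt$ with $j\geq1$, $v_1\in V$ and $v_2,\dots,v_j$ admissible. The \emph{series} of a union of cosets $g\gen b$ is the sum of the terms $[n\mapsto\ell(gb^n)]$ over these cosets. Thus $\gen a$ has series $D$.

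The only freedom in a reduced word is to slide powers of $b$, and $b$ is central in $V$. So the function $n\mapsto\ell(gb^n)$ of a reduced product of elements of $V$, possibly preceded by an element of $\A$, is the infimal convolution of the functions of the factors. Likewise, when the words on the left are reduced,
\begin{align*}
\ell(gtb^n)&=1+\min_c\big(\ell(gb^{kc})+p|n-c|\big),\\
\ell(t^{-1}vtb^n)&=2+\min_c\big(\ell(vb^{kc})+p|n-c|\big)\qquad(v\in V).
\end{align*}
By induction, all the functions below are profiles.

Let $F$ be the series of $V$, and $C$ that of $\{t^{-1}vt:v\in V\setminus\gen{b^k}\}$. The cosets $t^{-1}vt\gen b$ correspond to the cosets $v\gen{b^k}$, so $C=z^2(\Phi F-1)$. A reduced word in $V$ has the form
\[a^{x_0}(t^{-1}v_1t)a^{x_1}\cdots(t^{-1}v_nt)a^{x_n},\]
with $v_i\in V\setminus\gen{b^k}$ and $p\nmid x_i$ for $0<i<n$. Its coset corresponds to the list of residues $x_i\bmod p$ and cosets $v_i\gen{b^k}$. Hence $F=D+D^2CJ$, in agreement with \eqref{eq:defs}. The element is admissible when $n=0$ or $p\nmid x_0$, so the admissible elements have series $DJ$. Those $v$ for which $tvt^{-1}$ is reduced have series $(D-1)J$. Since the cosets $gt\gen b$ correspond to the cosets $g\gen{b^k}$, the series $M$ of $\A$ satisfies $M=z\Phi F+z\Phi(DJM)$.

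Cut a reduced word for $g\in G$ where it first reaches, and where it last leaves, its maximal height. This gives $g=g_1vg_2^{-1}$ with $v\in V$ and each $g_i$ either absent or in $\A$. The cosets of $g_1,v,g_2$ are determined by $g$, and the elements with given cosets are the $g_1b^nvg_2^{-1}$, $n\in\Z$. As a function of $n$, the value of $\ell$ on these elements is the convolution of the profiles of the factors, with that of $g_2$ reflected. The automorphism $a\mapsto a^{-1}$, $t\mapsto t$ shows that $M$ is invariant under reflection. Lemma \ref{lem:geo}(2) now gives \eqref{eq:S}; its three terms count the elements for which none, one or both of the $g_i$ are present.
\end{proof}

For $BS(2,4)$, for example, \eqref{eq:S} gives $S=1+4z+12z^2+36z^3+100z^4+272z^5+\cdots$.

\subsection{The odd case}
When $q$ is odd, the equations reduce to a finite system.

\begin{theorem}\label{thm:algebraic}
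If $q$ is odd, then $S(z)$ is algebraic over $\Q(z)$.
\end{theorem}

\begin{proof}
Since $p$ and $k$ are odd, only shapes with odd slopes occur, and these satisfy $f(n)\geq|n|$. Choose $R\geq4$ with $\lambda(n)\leq|n|$ for $|n|\geq R$. As $\lambda$ is subadditive,
\begin{equation}\label{eq:window}
(f*\lambda)(n)=\min_{|c|\leq R}\big(f(c)+\lambda(n-c)\big).
\end{equation}

We first show that each $\tau(f)$ is rational. The vector $\omega(n)=(\lambda(n+c)-\lambda(n))_{|c|\leq R}$ takes finitely many values, because $|\lambda(n+1)-\lambda(n)|\leq p$. For large $|n|$ and $0\leq r<k$, Lemma \ref{lem:geo}(1) gives
\[\lambda(kn+r)=2+\min\{\lambda(n)+pr,\ \lambda(n+1)+p(k-r)\}.\]
So $\omega(n)$ and $r$ determine both $\omega(kn+r)$ and $\lambda(kn+r)-\lambda(n)\geq2$. The series $\sum_{\omega(n)=\omega}z^{\lambda(n)}$ therefore form the solution $Y$ of a finite system $Y=Y_0+z^2AY$ with $Y_0$ and $A$ polynomial, and are rational. By \eqref{eq:window}, so is $\tau(f)$.

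Put $N_s=R(3k)^{p-|s|}$. On the monoid of shapes with odd slopes, impose $u_s^{N_s}u_{s'}=u_s^{N_s}$ whenever $s,s'$ have the same sign and $|s'|\geq|s|$. The quotient is finite. We claim that $\tau$ and $\Phi$ descend to it.

Suppose $f$ has at least $N_s$ slopes equal to $s$, say with $s>0$. Then $f$ and $fu_{s'}$ agree up to the end of this run of slopes, so $\tau(f)=\tau(fu_{s'})$ by \eqref{eq:window}. At any offset, the two restricted functions have the same minimum and agree up to the end of a run of at least $N_s/k-2$ slopes equal to $ks$. If $ks\geq p$ the resulting shapes are equal. Otherwise $N_s/k-2\geq N_{ks}$, and they are equal in the quotient. This proves the claim.

Thus \eqref{eq:C} and $J=1+(D-1)CJ$ become a finite polynomial system for the coordinates of $C$ and $J$. Its Jacobian at $z=0$ is the identity, so its power series solution is algebraic. By \eqref{eq:S}, so is $S$.
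\end{proof}

\section{The operators $L_H$}\label{sec:operators}

From now on $z$ is a real number in $(0,1)$. For $H\geq0$ of finite mass put
\[r(H)=\limsup_{j\to\infty} m(L_H^je)^{1/j}.\]

\subsection{Comparing paths}
Part (3) of the next lemma expresses the fact that the two sides of a valley can exchange powers of $b$, so that there are fewer valleys than pairs of sides.

\begin{lemma}\label{lem:compare}
Let $H,H'\geq0$ have finite mass, with $H_e>0$.
\begin{enumerate}
\item $r(HH')\geq m(H')\,r(H)$.
\item If $X\geq0$ is non-zero and $L_HX=X$, then $X_e>0$.
\item If $m(L_H^je)$ is bounded, then $\sum_j(L_{H^2}^je)_e<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from \eqref{eq:paths}, since $g*g'\leq g$ pointwise.

(2) Start from any shape, and repeatedly choose $g=e$ and the offset of a minimum point. This leads to $e$ by a path of positive weight.

(3) By \eqref{eq:paths}, a term of $(L_{H^2}^je)_e$ is given by two sequences $\bg,\bg'$ and an integer $N$ such that $\kappa=\kappa_\bg*\kappa_{\bg'}$ satisfies $\kappa(N+k^jc)=\kappa(N)+p|c|$ for all $c$. Choose $N_1+N_2=N$ with $\kappa_\bg(N_1)+\kappa_{\bg'}(N_2)=\kappa(N)$. Then $\kappa_\bg(N_1+k^jc)=\kappa_\bg(N_1)+p|c|$, and similarly for $N_2$. We obtain a weight-preserving injection into the set of pairs of paths for $L_H$, of length $j$, from $(e,e)$ to $(e,e)$.

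Call a step of such a pair \emph{wasteful} if it starts at $(e,e)$, has $g_i=g_i'=e$, and has offsets $1$ and $-1$. Suppose the $i$th step of a pair in the image is wasteful. As both paths are at $e$ before this step, any carry from the first $i-1$ digits can be absorbed into the $i$th digit at no extra cost. So $N_1$ and $N_2$ have optimal digits with $n_i\equiv1$ and $n_i'\equiv-1$ modulo $k$. Write $n_i+n_i'=ky$, and note that $|y|<|n_i|+|n_i'|$. Replace $n_i,n_i'$ by $0$ and add $y$ to $n_{i+1}$. This preserves $N_1+N_2$ and lowers the total cost, a contradiction. Hence no pair in the image has a wasteful step.

Cut pairs of paths into loops at their visits to $(e,e)$. The total weight $((L_H^je)_e)^2$ of all pairs of length $j$ is bounded, so the total weight of the first-return loops is at most $1$. Those beginning with a wasteful step have positive weight, by the proof of (2). The others therefore have total weight $\psi<1$, and the sum in (3) is at most $1/(1-\psi)$.
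\end{proof}

\subsection{Solutions}
We now regard $C$ as an unknown, with $J,E,F$ given by \eqref{eq:defs}. The power series of Proposition \ref{prop:formula} will be written $C_-(z)$, $E_-(z)$, and so on. Let $z_0$ be the radius of convergence of $m(C_-(z))$. Since $m(C_-)\leq S$, we have $\rho\leq z_0$.

A \emph{positive solution} is a pair $(z,C)$ satisfying \eqref{eq:C} with $C\geq0$ and $m((D-1)C)<1$. The iterates of $\N(z,\cdot)$ starting at $0$ increase to $C_-(z)$. So every positive solution has $C\geq C_-(z)$ and $z\leq z_0$. The coset of $t^{-1}at$ shows that $C_e>0$. If $(z,C_1)$ and $(z,C_2)$ are given, then \eqref{eq:defs} yields
\begin{equation}\label{eq:diff}
\N(z,C_1)-\N(z,C_2)=L_{E_1E_2}(C_1-C_2).
\end{equation}
In particular $\partial_C\N=L_{E^2}$.

\begin{lemma}\label{lem:lower}
\begin{enumerate}
\item If $z<z_0$, then $\sum_jm(L_{E_-^2}^je)<\infty$.
\item We have $z_0<\frac58$. If $z\leq z_0$, then $(z,C_-(z))$ is a positive solution with $m(E_-)<1$.
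\item If $z\leq z_0$, then $d:=m(D)-1\leq\frac{1-z_0}{2z_0}<1$. If $p\geq3$, then $z_0<\frac25$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:C} and dropping non-negative terms gives $C_-'\geq 2C_-/z+L_{E_-^2}C_-'$. Iterating this proves (1).

Every shape has $m(\Phi f)\geq1+z^p$, so (1) implies $(1+z^p)m(E_-)^2\leq1$ for $z<\min(z_0,1)$. As $m(E_-)\geq z(1+z)$, we get $z_0<\frac58$. The rest of (2) follows by monotone convergence.

For (3), take $z=z_0$ and $c=m(C_-)$. The inequality $c\geq z^2(m(F_-)-1)$ rearranges to $1-z^2(1+2d)\geq dc+z^2d/c$, and the right side is at least $2dz$. Hence $d\leq(1-z_0)/(2z_0)$, which is less than $1$ as $z_0>\frac13$. Finally, $d$ increases with $z$, and $d\geq2z$ if $p\geq3$.
\end{proof}

\subsection{The three cases}
From here until the end of Section \ref{sec:conj} we assume one of (A), (B), (C). We choose a real Banach algebra $\B$ of formal sums, a functional $\pi$ with $\pi(e)=1$, and a closed convex cone $\K$, as follows.
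\begin{itemize}
\item[(A)] Here $\PP$ is generated by $u=u_0$. Put $\Delta_w=u^{w+1}-u^w$. Let $\B$ consist of the sums $c+\sum_{w\geq0}y_w\Delta_w$ with finite norm $|c|+2\sum|y_w|$. Let $\pi=m$, and let $\K$ be given by $c,y_w\geq0$.
\item[(B)] Let $\B$ be the $\ell^1$ algebra on the shapes with odd slopes. Let $\pi(X)=X_e$ and $\K=\{X\geq0\}$.
\item[(C)] Let $\delta$ be the additive function on $\PP$ with $\delta(u_s)=(p-|s|)/2$, and let $\theta=\frac54$. Let $\B$ have norm $\sum|X_f|\theta^{\delta(f)}$, with $\pi$ and $\K$ as in (B).
\end{itemize}
In every case the norm is additive on non-negative elements. If $X\geq0$, then $\pi(X)\leq m(X)\leq\|X\|$, $X\K\subset\K$ and $X-\pi(X)e\in\K$. Put
\[\Phi'X=\Phi X-\pi(\Phi X)e,\qquad L'_HX=\Phi'(HX).\]

\begin{definition}
An element $H\geq0$ of $\B$ with $H_e>0$ is \emph{good} if $L_H'$ has norm less than $1$ on $\ker\pi$, $L'_H\K\subset\K$, and $\pi L_H\geq0$ on $\K$.

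A positive solution is \emph{tame} if $z\geq\frac13$, $C\in\B$ and $m(E)\leq1$. In case (A) we require $m(E)<1$, and in case (C) we also require $\|C-C_ee\|\leq\frac1{18}$.
\end{definition}

\begin{proposition}\label{prop:estimates}
\begin{enumerate}
\item The maps $\Phi$ and $\tau$ are bounded on $\B$ and analytic in $z$ for $0<z<\frac58$.
\item The solution $(z,C_-(z))$ is tame for $\frac13\leq z\leq z_0$.
\item If $E_1,E_2$ come from tame solutions, then $E_1$ and $E_1E_2$ are good. Moreover $\|C\|$ and $\|J\|$ are bounded, and the norms of $L'_{E_1}$ and $L'_{E_1E_2}$ on $\ker\pi$ are bounded away from $1$, uniformly over tame solutions. In case (A) this uniformity requires $m(E)$ to be bounded away from $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For complex $z$ with $|z|<\frac58$, we have $|\tau(f)|\leq\Lambda(|z|)\sum_n|z|^{f(n)}$. This is at most a constant times one plus the number of zero slopes of $f$, which suffices in (B) and (C). In (A), adding a point to the interval where $f$ vanishes shows that $|\tau(\Delta_w)|\leq2\Lambda(|z|)$. So $\tau$ is bounded and analytic. The map $\Phi$ is a polynomial in $z$, and $\pi\Phi$ is bounded. Part (1) will therefore follow from the bounds on $\Phi'$ below.

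\emph{Case} (A). The shape $u^w$ is $n\mapsto2\operatorname{dist}(n,[0,w])$. If $w\geq k-1$, every residue class modulo $k$ meets $[0,w]$, and a class that meets it $i$ times contributes $u^{i-1}$ to $\Phi u^w$. If $w\leq k$, then $\Phi u^w$ is a multiple of $e$ plus $\beta_wu$, where $\beta_w=z^{k-w}$ if $k-w$ is even and $\beta_w=0$ otherwise. Hence
\[\Phi'e=\beta_0\Delta_0,\qquad \Phi'\Delta_w=\begin{cases}(\beta_{w+1}-\beta_w)\Delta_0&\text{if }w\leq k-1,\\ \Delta_{\lfloor(w+1)/k\rfloor-1}&\text{if }w\geq k-1.\end{cases}\]
So $\Phi'$ has norm at most $1$ on $\ker\pi$, and for $H\geq0$ the norm of $L'_H$ there is at most $m(H)$.

Now $D=1+zu$. For $w\leq k-2$ we have
\[\Phi'(D\Delta_w)=\big((1-z)\beta_{w+1}+z\beta_{w+2}-\beta_w\big)\Delta_0\in\K,\]
because $\beta_w=z^2\beta_{w+2}$. It follows that $\Phi'(D\K)\subset\K$. Also $m(\Phi\Delta_w)\geq0$, with strict inequality for $w=0$. Thus
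\begin{equation}\label{eq:goodA}
H=DH'\text{ is good whenever }0\leq H'\in\B,\ H'_e>0\text{ and }m(H)<1.
\end{equation}

For $X\geq0$ we have $\|X\|=m(X)+2\mu(X)$, where $\mu(X)=\sum wX_{u^w}$. The condition $m(E)\leq1$ bounds $m(C)$ and $m(J)$. Since $\mu(XY)=\mu(X)m(Y)+m(X)\mu(Y)$ and $\mu(\Phi u^w)\leq w+1$, we get
\[\mu(\N(z,C))\leq m(E)^2\mu(C)+O(1).\]
Applied to the iterates converging to $C_-$, this gives (2). Applied to a tame solution, it bounds $\mu(C)$, and hence $\mu(J)$, which completes (3).

\emph{Case} (B). Here $k\geq p$, so a block of $k$ slopes with sum $s\in(-p,p)$ contains slopes of both signs. Moving such a block one place to the right strictly increases its sum, so each odd $s$ arises from at most one offset. The corresponding power of $z$ is the smaller of the absolute sums of the positive and of the negative slopes in the block. This is at least $(k-|s|)/2$. Therefore
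\[\|\Phi'\|\leq\sum_{|s|<p,\ s\text{ odd}}z^{(p-|s|)/2}=d.\]
As $\|X\|=m(X)$ for $X\geq0$, parts (2) and (3) follow from Lemma \ref{lem:lower}.

\emph{Case} (C). Let $z^\nu g$ be a term of $\Phi f$ with $g\neq e$. Consider a block whose positive slopes sum to $A$ and whose negative slopes sum to $-B$. It contributes $(q-A-B)/2$ to $\delta(f)$. If $|A-B|<p$, its contribution to $\delta(g)$ is
\[\frac{p-|A-B|}2=\frac{q-A-B}2+\min(A,B)-\frac{q-p}2.\]
At most one block has $A,B>0$, and for that block $\min(A,B)=\nu$. So $\delta(g)\leq\delta(f)+\nu-(q-p)/2$. Since $\theta z\leq1$, $k\leq1+(q-p)/3$ and $q-p\geq64$,
\[\|\Phi'\|\leq k\theta^{-(q-p)/2}<\tfrac1{50}.\]

Let $\frac13\leq z\leq z_0$, so that $z<\frac25$ and $\frac23\leq d<1$. We have $d=\sum_{i\geq1} n_iz^i$ with $n_i$ non-increasing, so
\[\|D-1\|=\sum_{i\geq1} n_i(\theta z)^i\leq\frac{\theta(1-z)}{1-\theta z}\,d\leq\tfrac32d.\]
Suppose $C\geq0$ has $m(E)\leq1$ and $\|C-C_ee\|\leq\frac1{18}$. Then $d\,m(C)\leq1-z(1+d)\leq\frac49$, and $m(C)\leq\frac23$. Hence
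\[\|(D-1)C\|\leq\tfrac32\big(\tfrac49+\tfrac1{18}\big)=\tfrac34,\qquad\|J\|\leq4,\qquad\|E\|\leq4.\]
As $z^2F=zE(1+C)$, we obtain
\begin{equation}\label{eq:strict}
\|\N(z,C)-\pi(\N(z,C))e\|\leq\tfrac1{50}\cdot\tfrac25\cdot4\cdot\tfrac{31}{18}<\tfrac1{18}.
\end{equation}
Applied to the iterates converging to $C_-$, this gives (2). The operators in (3) have norm at most $\frac{16}{50}$.
\end{proof}

By (2), the power series $C_-(z)$ converges absolutely in $\B$ at $z_0$. So it is analytic on $(0,z_0)$ and continuous on $(0,z_0]$.

\subsection{Renewal}
If $H$ is good, then $\sum_j (L'_H)^j$ converges geometrically, because $L_H'$ takes values in $\ker\pi$. Define
\[h_H=\pi L_H(1-L_H')^{-1},\qquad X_H=(1-L'_H)^{-1}e,\qquad K(H)=h_H(e).\]
The functional $h_H$ is non-negative on $\K$. The next lemma is a standard renewal argument. Its value for us is that $1-L_H$ is invertible even when $r(H)>1$.

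\begin{lemma}\label{lem:renewal}
Let $H$ be good.
\begin{enumerate}
\item $K(H)-1$ and $r(H)-1$ have the same sign. If $K(H)<1$, then $\sum_jL_H^j$ converges.
\item If $K(H)\neq1$, then $1-L_H$ is invertible, and
\[(1-L_H)^{-1}Y=(1-L'_H)^{-1}Y+\frac{h_H(Y)}{1-K(H)}X_H.\]
\item If $K(H)=1$, then $\|L_H^je\|$ is bounded, $h_HL_H=h_H$, and $L_HX_H=X_H\geq0$. Moreover $(1-x)\sum_jx^j(L_H^je)_e$ has a positive limit as $x\uparrow1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the subscripts. Put $K_j=\pi L(L')^{j-1}e$ and $a_j=\pi(L^je)$. The $K_j$ are non-negative, decay exponentially and sum to $K$. From $LY=L'Y+\pi(LY)e$ we obtain (2), as well as
\[a_0=1,\qquad a_j=\sum_{i=1}^jK_ia_{j-i},\qquad L^je=\sum_{i=0}^ja_i(L')^{j-i}e.\]
So $\sum a_jx^j=(1-\sum K_jx^j)^{-1}$. Hence $\limsup a_j^{1/j}-1$ has the sign of $K-1$, and $a_j\leq1$ if $K=1$. Since $a_j\leq m(L^je)\leq\|L^je\|$, this proves the first claims of (1) and (3). The second claim of (1) follows from
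\[L^jY=(L')^jY+\sum_{i=1}^j\pi\big(L(L')^{i-1}Y\big)L^{j-i}e.\]

If $K=1$, the identities $hL=h$ and $LX=X$ are immediate, and for $0<x<1$
\[\sum_jx^jL^je=\frac{(1-xL')^{-1}e}{1-\sum K_jx^j}.\]
Letting $x\uparrow1$ shows that $X\geq0$. Then $X_e>0$ by Lemma \ref{lem:compare}(2), which gives the last claim.
\end{proof}

\section{The growth series of $BS(p,q)$}\label{sec:main}

We first locate $\rho$ on the branch $C_-$, then construct a second branch, and finally compare the two.

\begin{proposition}\label{prop:order}
We have $K(E_-^2)<1$ on $[\frac13,z_0)$ and $K(E_-^2)=1$ at $z_0$. Furthermore $\rho<z_0$, with $K(E_-)<1$ on $[\frac13,\rho)$ and $K(E_-)=1$ at $\rho$.
\end{proposition}

\begin{proof}
Both functions are continuous on $[\frac13,z_0]$. Lemmas \ref{lem:lower}(1) and \ref{lem:renewal} give $K(E_-^2)<1$ for $z<z_0$. If this also held at $z_0$, the implicit function theorem would continue $C_-$ analytically past $z_0$, contrary to Pringsheim's theorem. So $K(E_-^2)=1$ at $z_0$, and $\sum_j(L^j_{E_-^2}e)_e$ diverges there. By Lemmas \ref{lem:compare}(3) and \ref{lem:renewal}, $K(E_-)>1$ at $z_0$.

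For $z<\rho$ we have $z\sum_jm(L^j_{E_-}e)\leq m(M_-)\leq S(z)<\infty$, so $K(E_-)<1$. By continuity, $\rho<z_0$ and $K(E_-)\leq1$ at $\rho$. If this inequality were strict, then \eqref{eq:S} and Lemma \ref{lem:renewal}(1) would show that $S$ converges beyond $\rho$.
\end{proof}

The next lemma controls the other solutions for $z\geq\rho$, which is exactly the range we need.

\begin{lemma}\label{lem:upper}
Let $(z,C)$ be a positive solution with $z\geq\rho$ and $C\neq C_-(z)$. Then $m(E)\leq1$, and in case \emph{(A)} $m(E)$ is at most a constant less than $1$. If the solution is tame, then $K(E)>1$ and $K(E^2)>1$.
\end{lemma}

\begin{proof}
Put $X=C-C_-\geq0$. By \eqref{eq:diff}, $L_{EE_-}X=X$. Since $X_e>0$, this gives $r(EE_-)\leq1$. On the other hand $r(E_-)$ is non-decreasing in $z$, so $r(E_-)\geq1$. Lemma \ref{lem:compare}(1) yields $m(E)\leq1$.

In case (A), put $H=DE_-/(1+z)$. Then $EE_-=z(1+z)JH$, so the same lemma gives $m(E)r(H)\leq1$. Since $r(H)$ is non-decreasing in $z$, it suffices to show that $r(H)>1$ at $z=\rho$. There $H$ is good by \eqref{eq:goodA}, and $r(H)\geq r(E_-)=1$. Suppose $r(H)=1$, and put $Y=X_H$ and $h=h_{E_-}$. By Lemma \ref{lem:renewal}(3),
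\[h(Y)=h(L_HY)=h\Big(\frac{DY}{1+z}\Big)=h(Y)+\frac z{1+z}\,h(\Delta_0Y).\]
But $h(\Delta_0Y)\geq Y_e\,h(\Delta_0)\geq Y_e\,z\,m(\Phi\Delta_0)>0$, a contradiction.

Now suppose the solution is tame. Then $EE_-$ is good and $1-L_{EE_-}$ is not invertible, so $r(EE_-)=1$. We have $E=BE_-$, where $B=1+(D-1)XJ\geq0$ and $m(B)>1$. Thus $r(E)\geq m(B)r(E_-)>1$ and $r(E^2)\geq m(B)r(EE_-)>1$.
\end{proof}

The behaviour at $z_0$ in the next proposition is the one familiar from finite positive systems, as in the Drmota-Lalley-Woods theorem \cite[\S VII.6]{FS}.

\begin{proposition}\label{prop:curve}
There is an analytic curve of tame solutions that follows $(z,C_-(z))$ for $\frac13<z\leq z_0$, and then returns to a solution $(\rho,C_+)$ with $C_+\neq C_-(\rho)$.
\end{proposition}

\begin{proof}
\emph{Local description.} Let $(z_*,C_*)$ be tame and put $c_*=\pi(C_*)$. For $(z,c)$ near $(z_*,c_*)$, consider the map
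\begin{equation}\label{eq:contract}
C\longmapsto ce+\N(z,C)-\pi(\N(z,C))e
\end{equation}
on the affine space $\{\pi=c\}$. Its derivative is $L'_{E^2}$, so it is a contraction of a small ball about $C_*+(c-c_*)e$. Its fixed point $C(z,c)$ is analytic in $(z,c)$.

The centre of the ball is non-negative, and the map preserves non-negativity on the ball. Indeed, the coefficient of $e$ stays near $(C_*)_e>0$, and the other coefficients are those of $\N(z,C)$. So $C(z,c)\geq0$. The solutions of \eqref{eq:C} near $(z_*,C_*)$ are the pairs $(z,C(z,c))$ with
\[c=\Psi(z,c):=\pi\big(\N(z,C(z,c))\big).\]
In particular they are all positive. In case (C) they satisfy $\|C-C_ee\|<\frac1{18}$, since $C_*$ does by \eqref{eq:strict}.

\emph{The turn.} Apply this at $(z_0,C_-(z_0))$. The partial derivative $Y=\partial_z\N$ is non-negative, with $Y_e>0$. Hence
\[\partial_z\Psi=\pi(Y)+h_{E^2}\big(Y-\pi(Y)e\big)>0.\]
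So the nearby solutions form an analytic curve parametrised by $c$. They are tame, since $m(E_-(z_0))<1$. For $c\leq c_*$ the curve is the branch $C_-$, because $\pi(C_-(z))$ is continuous and strictly increasing. For $c>c_*$, positivity gives $z(c)\leq z_0$, and therefore $C\neq C_-(z(c))$. The function $z(c)$ is analytic and non-constant, so it has negative derivative just to the right of $c_*$. We obtain an analytic family of tame solutions $C_+(z)\neq C_-(z)$ on some interval $(z_1,z_0)$.

\emph{The return.} It remains to show that such a family extends to $z_1$ whenever $z_1\geq\rho$, and beyond $z_1$ if $z_1>\rho$. By Lemma \ref{lem:upper}, the uniform bounds of Proposition \ref{prop:estimates}(3) hold along the family. Each member is a fixed point of \eqref{eq:contract}, so these bounds and \eqref{eq:diff} give
\[\|C_+(z)-C_+(z')\|=O\big(|z-z'|+|\pi(C_+(z))-\pi(C_+(z'))|\big)\]
uniformly, for $|z-z'|$ small. Hence $C_+(z)$ converges along some sequence $z\downarrow z_1$. The limit $(z_1,C_*)$ is a tame solution.

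We have $C_*\neq C_-(z_1)$, because $K(E_-^2)<1$ at $z_1$ makes the branch $C_-$ locally unique there. By Lemmas \ref{lem:upper} and \ref{lem:renewal}(2), $1-L_{E^2}$ is invertible at $(z_1,C_*)$. The implicit function theorem now extends $C_+$ analytically across $z_1$. The new solutions are positive by the local description, and those with $z\geq\rho$ are tame by Lemma \ref{lem:upper}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $q=kp$ with $p,k\geq2$. Suppose that $p=2$, or that $q$ is odd and $q\geq p^2$, or that $q-p\geq64$. Then the growth series of $BS(p,q)$ with respect to $\{a,t\}$ is not rational.
\end{theorem}

\begin{proof}
At a tame solution with $K=K(E)\neq1$, let $\widetilde S$ be the value of the right side of \eqref{eq:S}. By Lemma \ref{lem:renewal}(2), $(1-K)^2\widetilde S$ extends to an analytic function $T$ on the whole curve of Proposition \ref{prop:curve}. On the initial part of the curve, where $\frac13<z<\rho$, we have $\widetilde S=S(z)$.

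Suppose that $S=P/Q$ for coprime polynomials $P,Q$. By Pringsheim's theorem $Q(\rho)=0$, and so $P(\rho)\neq0$. The identity
\[Q(z)\,T=P(z)(1-K)^2\]
holds on the initial part of the curve, and hence on all of it. At the endpoint $(\rho,C_+)$ it gives $K=1$. This contradicts Lemma \ref{lem:upper}.
\end{proof}

Combining this with Theorem \ref{thm:algebraic} gives the following.

\begin{corollary}
If $p$ and $k$ are odd and $3\leq p\leq k$, then the growth series of $BS(p,kp)$ with respect to $\{a,t\}$ is algebraic and not rational.
\end{corollary}

\section{The conjugacy growth series of $BS(p,q)$}\label{sec:conj}

As in \cite{CEH}, we separate the conjugacy classes by their $t$-exponent sum, and find that cyclic permutation produces a logarithmic singularity.

\begin{theorem}\label{thm:conj}
Under the hypotheses of Theorem \ref{thm:main}, the conjugacy growth series of $BS(p,q)$ with respect to $\{a,t\}$ is transcendental, and the conjugacy growth rate equals the standard growth rate.
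\end{theorem}

\begin{proof}
We show that $\Gamma(\rho)=\infty$ and that $\Gamma(z)=O(\log\frac1{\rho-z})$ as $z\uparrow\rho$. Then $\Gamma$ has radius of convergence $\rho$. It is not algebraic, since an algebraic function that is unbounded at $\rho$ grows like a negative power of $\rho-z$.

Let $L=L_{E_-}$, and let $\M_j$ be the set of elements $v_1t\cdots v_jt$ with all $v_i$ admissible. In each admissible coset of $\gen b$ fix a representative minimising $\ell$; we may take $v_*=at^{-1}ata^{-1}$ as one of them. Each $g\in\M_j$ is uniquely $b^Nv_1t\cdots v_jt$ with the $v_i$ representatives. Call $(v_1,\dots,v_j)$ the \emph{type} of $g$. With $g_i(n)=\ell(v_ib^n)-\ell(v_i)$ we have
\[\ell(g)=\sum_i(\ell(v_i)+1)+\kappa_\bg(N),\qquad W_j(z):=\sum_{g\in\M_j}z^{|g|}=\tau(L^je).\]
By Proposition \ref{prop:order} and Lemma \ref{lem:renewal}(3), $W_j(\rho)$ is bounded. As $|g|\geq j$ on $\M_j$, we get $W_j(z)=O((z/\rho)^j)$ for $z\leq\rho$.

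\emph{Upper bound.} Take a shortest word in a conjugacy class. Its path in the Bass-Serre tree meets the axis or the fixed set of the element, so after a cyclic permutation it starts there. If the exponent sum is $0$, a further cyclic permutation, to a vertex of maximal height, gives an element of $V$. These classes contribute at most $\tau(F_-)$, which is finite at $\rho$.

If the exponent sum is $j>0$, then in each period the axis has $j$ edges on which it reaches a new maximal height. Cutting the word just after crossing these edges gives $j$ shortest representatives in $\M_j$, whose types are the cyclic permutations of one sequence. They are distinct unless this sequence has a period $i\leq j/2$.

Fix such an $i$. In an element whose type has period $i$, replace $v_n$ by $at^{-1}atv_n$ for any set of indices $n>i$. Each replacement increases word length by at most $4$, by Lemma \ref{lem:geo}(2). The result lies in $\M_j$ and determines both the original element and the set of indices. So the elements of period $i$ contribute at most $(1+z^4)^{-j/2}W_j(z)$ to $W_j(z)$. Inversion accounts for negative exponent sums, and therefore
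\[\Gamma(z)\leq\tau(F_-)+2\sum_{j\geq1}\Big(\frac1j+j(1+z^4)^{-j/2}\Big)W_j(z)=O\Big(\log\frac1{\rho-z}\Big).\]

\emph{Lower bound.} Write $\kappa=\kappa_\bg$. Call $g\in\M_j$ \emph{special} if $v_1=v_*$, $k\mid N$, and $\kappa(N+k^jc)=\kappa(N)+p|c|$ for all $c$. For $v_1=v_*$ we have $g_1(n)=p|n|-2$ when $n\neq0$, so the step with offset $0$ leads from $e$ to $e$. The sum of $z^{\ell(g)}$ over the special elements is therefore $z^6(L^{j-1}e)_e$. Also, a special element has optimal digits with $n_1=0$, and so
\begin{equation}\label{eq:slack}
\kappa(N-c)<\kappa(N)+p|c|\qquad\text{for }c\neq0.
\end{equation}

Conjugation by a power of $b$ preserves the type and replaces $N$ by $N'=N+c(k^j-1)$ for some $c$. If $c\neq0$ and both elements are special, then $\kappa(N')+p|c|=\kappa(N-c)$. So \eqref{eq:slack} gives $\kappa(N')<\kappa(N)$, and by symmetry $\kappa(N)<\kappa(N')$, which is absurd.

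By Collins' lemma \cite[Theorem IV.2.5]{LS}, conjugate elements of $\M_j$ differ by a cyclic permutation of the factors $v_it$, followed by conjugation by a power of $b$. Hence a conjugacy class contains at most $j$ special elements, and at $z=\rho$
\[\Gamma(\rho)\geq\rho^6\sum_{j\geq1}\frac{(L^{j-1}e)_e}j=\rho^6\int_0^1\sum_{j\geq0}x^j(L^je)_e\,dx=\infty\]
by Lemma \ref{lem:renewal}(3).
\end{proof}

\section{Conjectures and open questions}\label{sec:open}

Theorem \ref{thm:main} omits finitely many pairs with $p\mid q$, the smallest being $(3,6)$. Proposition \ref{prop:formula} holds for these pairs, but we lack the estimates of Proposition \ref{prop:estimates}. When $p\nmid q$, as for $BS(2,3)$, the element $a^p$ is not central in $V$, and a different approach is needed.

\begin{conjecture}
For all $1<p<q$, the growth series of $BS(p,q)$ with respect to $\{a,t\}$ is not rational.
\end{conjecture}

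When $q$ is even, profiles can have arbitrarily many zero slopes, and the finite quotient used for Theorem \ref{thm:algebraic} is not available.

\begin{conjecture}
If $1<p<q$, $p\mid q$ and $q$ is even, then this growth series is transcendental.
\end{conjecture}

All our results concern the standard generators, so we end with the following.

\begin{question}
Does $BS(2,4)$ have rational growth with respect to some finite generating set?
\end{question}

\begin{thebibliography}{99}

\bibitem{AF} J. Adams and E. M. Freden, \emph{Growth in Baumslag-Solitar groups II: the Bass-Serre tree}, Internat. J. Algebra Comput. 30 (2020).

\bibitem{Brazil} M. Brazil, \emph{Growth functions for some nonautomatic Baumslag-Solitar groups}, Trans. Amer. Math. Soc. 342 (1994), 137--154.

\bibitem{CEH} L. Ciobanu, A. Evetts and M.-C. Ho, \emph{The conjugacy growth of the soluble Baumslag-Solitar groups}, arXiv:1908.05321.

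\bibitem{CEG} D. J. Collins, M. Edjvet and C. P. Gill, \emph{Growth series for the group $\langle x,y\mid x^{-1}yx=y^l\rangle$}, Arch. Math. (Basel) 62 (1994), 1--11.

\bibitem{DL} V. Diekert and J. Laun, \emph{On computing geodesics in Baumslag-Solitar groups}, Internat. J. Algebra Comput. 21 (2011), 119--145.

\bibitem{EJ} M. Edjvet and D. L. Johnson, \emph{The growth of certain amalgamated free products and HNN-extensions}, J. Austral. Math. Soc. Ser. A 52 (1992), 285--298.

\bibitem{FS} P. Flajolet and R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{FKS} E. M. Freden, T. Knudson and J. Schofield, \emph{Growth in Baumslag-Solitar groups I: subgroups and rationality}, LMS J. Comput. Math. 14 (2011), 34--71.

\bibitem{GH} R. Grigorchuk and P. de la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems 3 (1997), 51--89.

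\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{SS} A. P. S\'anchez and M. Shapiro, \emph{Growth in higher Baumslag-Solitar groups}, arXiv:1605.01131.

\end{thebibliography}

\end{document}
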